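\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\fB}{{\mathfrak B}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\bk}{{\bf k}}
\newcommand{\sA}{{\mathsf A}}
\newcommand{\sB}{{\mathsf B}}
\newcommand{\sT}{{\mathsf T}}
\newcommand{\la}{\lessapprox}
\newcommand{\gen}[1]{[\![#1]\!]}
\newcommand{\av}[1]{\langle #1\rangle}
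\newcommand{\step}[1]{\par\medskip\noindent{\bf #1}\par\nobreak\smallskip\noindent}

\title[Invariant measures for generalized BO]
{Invariant measures and long time behaviour for generalized Benjamin-Ono equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We add a small defocusing term, such as $\e\partial_x(u^3)$, to the Benjamin-Ono equation on the torus. We prove that for large smooth data given by a gaussian Fourier series, the solution is global and almost periodic in time with probability tending to one as $\e\to0$. No external parameter is used. We also prove that the invariant measures of Tzvetkov and Visciglia of high enough order survive the perturbation: they are limits in total variation of absolutely continuous invariant measures of the perturbed equations.
\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the recurrence of large and smooth solutions of a Hamiltonian PDE in the absence of an integrable structure. For the periodic Benjamin-Ono equation, Tzvetkov and Visciglia \cite{TV1,TV2} attached weighted gaussian measures to the higher conservation laws, proved their invariance, and deduced that almost every regular solution is recurrent. The programme was completed in \cite{TV3,Deng,DTV}. G\'erard and Kappeler \cite{GK} then constructed global Birkhoff coordinates and showed that every $L^2$ solution is almost periodic, and further invariant measures were derived from these coordinates in \cite{Tz2}. All these results rest on integrability, and they say nothing once the nonlinearity is modified, however slightly. Our aim is to show that the phenomenon discovered in \cite{TV2} is nevertheless stable.

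Consider the generalized Benjamin-Ono equation
\begin{equation}\label{gbo}
\partial_tu=\partial_x\big(|D|u-u^2+\e F'(u)\big),\qquad x\in\R/2\pi\Z,
\end{equation}
where $u$ is real with mean zero, $\e>0$, and
\begin{equation}\label{hyp}
F\text{ is a real polynomial of degree at least four with }F''''\ge0 .
\end{equation}
This covers all the defocusing powers $F=u^{2m}$, $m\geq2$. For $F=u^4/4$, a scaling turns \eqref{gbo} into the equation with $\e=1$ on a torus of length $2\pi/\e$, for waves of amplitude $\e$. The only known conservation laws of \eqref{gbo} are the mean, the $L^2$ norm and the energy. We write $H^\sigma$ for the Sobolev space of mean zero functions, and we recall that solutions continuous in $H^\sigma$, $\sigma>3/2$, are unique. Let $\mu_s$ be the law of
\begin{equation}\label{series}
\sum_{n\ne0}\frac{g_n}{|n|^s}e^{inx},\qquad g_{-n}=\overline{g_n},
\end{equation}
where the $(g_n)_{n>0}$ are independent centered complex gaussians with any fixed common variance. It is carried by $H^\sigma$ for every $\sigma<s-1/2$. Let $\gamma_n(u)$ be the actions of the Benjamin-Ono equation (see Theorem~\ref{birk}). Here is our main result.

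\begin{thm}\label{main}
There is an absolute constant $s_0$ with the following property. Let $s\ge s_0$ and let $F$ satisfy \eqref{hyp}. Then there are sets $\Sigma_\e$, compact in $H^\sigma$ for every $\sigma<s-1/2$, such that
$$\lim_{\e\to0^+}\mu_s(\Sigma_\e)=1$$
and such that for every $u_0\in\Sigma_\e$ the solution of \eqref{gbo} with $u(0)=u_0$ is global, stays in $\Sigma_\e$, and is almost periodic with values in each of these spaces. Moreover
$$\sup_{t\in\R}\ \sup_{n\ge1}|\gamma_n(u(t))-\gamma_n(u_0)|\le\e^{1/10}.$$
\end{thm}

The second result concerns the measures themselves.

\begin{thm}\label{meas}
In the setting of Theorem~\ref{main}, let $\varrho\ll\mu_s$ be a finite measure invariant under the Benjamin-Ono flow, that is under \eqref{gbo} with $\e=0$. Then there are measures $\varrho_\e\ll\mu_s$, carried by $\Sigma_\e$ and invariant under \eqref{gbo}, which converge to $\varrho$ in total variation as $\e\to0^+$.
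\end{thm}

After the change of normalization $u(t)\mapsto-2u(-t)$, this applies to the measures $\rho_{k/2,R}$ of \cite{TV2,TV3} for all $k\ge2s_0$. Since almost periodic functions are recurrent, we also obtain a counterpart of \cite[Corollary 1.3]{TV2}.

\begin{cor}
Let $s\ge s_0$ and $\sigma<s-1/2$. With $\mu_s$ probability tending to one as $\e\to0^+$, the solution of \eqref{gbo} is bounded in $H^\sigma$ on the whole time axis, and $\|u(t_n)-u_0\|_{H^\sigma}\to0$ along some sequence $t_n\to\infty$.
\end{cor}

Let us compare these statements with what is known. For perturbations of the Benjamin-Ono equation, finite dimensional invariant tori were constructed in \cite{LY}, and stability over long but finite times was proved in \cite{BG} for small data and in \cite{BaG} for bounded perturbations. The closest work is that of Huang \cite{Hu}. It constructs infinite dimensional tori for \eqref{gbo} near $u=0$, in $H^\sigma$ for any $\sigma>5/2$ and for both signs of the quartic term, by exciting a lacunary sequence of modes with amplitudes chosen along the proof. For other equations, infinite dimensional tori were obtained with external parameters in \cite{Po,Bo,BCGP} and without them in \cite{BGR,WY}; see \cite[Section 1.3]{Hu} for further results, including the full dimensional tori of Bernier and Procesi. Kuksin \cite{Ku} asked for full dimensional tori whose actions decay only polynomially, which is the decay of \eqref{series}. We know of no earlier theorem in the literature in which the almost periodic solutions of a perturbed integrable PDE without external parameters have positive measure for \eqref{series}. In Theorem~\ref{main} the data are in addition large, and the perturbation is critical in the sense of \cite{LY}: it loses as many derivatives as the homological equation gains.

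The proof is a KAM iteration in Birkhoff coordinates, which has to overcome four difficulties. First, with polynomial decay there are too many harmonics for a Diophantine condition to be of use. We measure Hamiltonians in $\ell^p$ with $p$ small, so that only a fractional moment of each inverse divisor is needed. Second, the actions are our only parameters and the high ones are tiny. We reveal their binary digits gradually and use at each step only the randomness which remains, so that nothing has to be differentiated on a Cantor set. Third, at high frequency the twist created by the perturbation is larger than that of the Benjamin-Ono equation. We show that under \eqref{hyp} the two have the same sign. Fourth, the loss of a derivative is handled in a class of symbols which have asymptotic expansions along lines. Finally, to pass from actions to sets of positive $\mu_s$ measure, we use the idea of \cite{TV2} of differentiating the measure of a transported set, in the quantitative form of \cite{Tz1}.

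Several other ingredients have antecedents. Our monomials are modelled on those of \cite{Bo}, the gradual activation of modes comes from \cite{Po,BGR}, and our symbols are relatives of the T\"oplitz-Lipschitz matrices of \cite{EK}. Fractional moments of small denominators go back to localization theory \cite{AM}, and they appear in the study of invariant tori in \cite{TL}. The device of freezing the momentum and, for small data, the expansion \eqref{toep} and the diagonal twist $-\frac\e2\av{\int F''''(u)}$ are also found in \cite{Hu}.

The value of $s_0$ given by the proof is very large. We do not treat the focusing sign, for which the two twists compete, and we prove nothing about the complement of $\Sigma_\e$.

\begin{notation}
Integrals in $x$ are normalized to have mass one. A mean zero function is identified with its Fourier sequence $v=(v_n)_{n\ne0}$. Sequences may be complex, and $v$ is called real if $v_{-n}=\overline{v_n}$. We set
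$$J_n=v_nv_{-n},\qquad P=\sum_{n\ge1}J_n,\qquad(\tau_\alpha v)_n=e^{in\alpha}v_n,$$
$$(X_f)_n=in\,\partial f/\partial v_{-n},\qquad\{f,g\}=df[X_g].$$
Thus $P$ generates the translations $\tau_\alpha$. The truncation to $|n|\le d$ is $\Pi_d$, and $\av f$ is the average of $f$ over all the rotations $v_{\pm n}\mapsto e^{\pm i\vartheta_n}v_{\pm n}$; it is a function of $J$. For a set $\Xi$ of actions, $\T_\Xi$ is the set of real $v$ with $J\in\Xi$. We write $\mu=\mu_s$ and $\mu(\Xi)=\mu(\T_\Xi)$. Throughout,
$$p=1/60,\qquad A=15a,\qquad s\ge s_0=50a^2,$$
where $a$ is a large absolute integer fixed in Section~\ref{seciter}. Constants in $\lesssim$ and $O(\cdot)$ may depend on $s$, $a$, $F$ and the set $\Xi$ in \eqref{Xi}. They never depend on $\e$ or on the step of the iteration.
\end{notation}

\section{On the structure of the perturbation}\label{secstr}
The aim of this section is Proposition~\ref{struc}, which places the perturbation in a suitable class. We begin with the facts we need from \cite{GK} and \cite{GKT}.

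Let $\Pi^+$ be the projector on the Hardy space and let $S$ be multiplication by $z=e^{ix}$. The Lax operator $L_uh=-i\partial_xh-\Pi^+(uh)$ has eigenvalues $\lambda_0<\lambda_1<\cdots$ and orthonormal eigenfunctions $e_n$, normalized by $\langle1|e_0\rangle>0$ and $\langle e_n|Se_{n-1}\rangle>0$.

\begin{thm}[G\'erard, Kappeler, Topalov]\label{birk}
The numbers $\gamma_n=\lambda_n-\lambda_{n-1}-1$ are nonnegative and $\lambda_n=n-\sum_{l>n}\gamma_l$. Set, with products over $l\ge1$,
$$\kappa_0=\prod_l\Big(1-\frac{\gamma_l}{\lambda_l-\lambda_0}\Big),\qquad
\kappa_n=\frac1{\lambda_n-\lambda_0}\prod_{l\ne n}\Big(1-\frac{\gamma_l}{\lambda_l-\lambda_n}\Big),$$
$$\beta_n=\Big(1-\frac{\gamma_n}{\lambda_n-\lambda_0}\Big)\prod_{l\ne n}\Big(1-\frac{\gamma_n\gamma_l}{(\lambda_{l-1}-\lambda_{n-1})(\lambda_l-\lambda_n)}\Big),$$
and $\zeta_n=\langle1|e_n\rangle/\sqrt{\kappa_n}$. Then $\zeta_0=1$ and, for $n\ge1$, $|\zeta_n|^2=\gamma_n$,
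$$\langle e_n|Se_{n-1}\rangle=\sqrt{\beta_n},\qquad
\langle e_l|Se_{n-1}\rangle=\sqrt{\frac{\beta_n\kappa_l}{\kappa_n}}\,\frac{\zeta_n\overline{\zeta_l}}{\lambda_l-\lambda_{n-1}-1}\quad(l\ne n).$$
For every $\sigma\ge0$ the map $\fB:u\mapsto v$, $v_n=-\sqrt n\,\zeta_n$, is a real analytic symplectic diffeomorphism of $H^\sigma$. It commutes with translations, $\fB(0)=0$ and $d\fB(0)={\rm Id}$. It transforms the Benjamin-Ono energy into $H_2+H_4$, where
$$H_2=\sum_nnJ_n,\qquad H_4=-\sum_{n,j}\sA_{nj}J_nJ_j,\qquad\sA_{nj}=\frac1{\max(n,j)}.$$
\end{thm}

With $\Psi=\fB^{-1}$, equation \eqref{gbo} becomes $\dot v=X_H(v)$, where
$$H=H_2+H_4+\e V,\qquad V(v)=\int F(\Psi(v))\,dx .$$
We shall work on the compact convex set of actions
\begin{equation}\label{Xi}
\Xi=\{\xi:\ 0\le\xi_n\le Bn^{-2s}\log(n+1)\text{ for all }n,\ \ \xi_n\ge\delta_0\text{ for }n\le n_0\}.
\end{equation}

\subsection*{Sequences}
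For a sequence $b(n)$ and $\Lambda\ge1$, let $|b|_{S(\Lambda)}$ be the least $C$ such that $\sup|b|\le C$ and, for some numbers $|c_i|\le C$,
$$\Big|b(n)-\sum_{0\le i<A}c_i(\Lambda/n)^i\Big|\le C(\Lambda/n)^A\qquad(n\ge\Lambda).$$
If $c(n)=t+b(n)/n$ we set $|c|_{T(\Lambda)}=|t|+|b|_{S(\Lambda)}$. The following properties are immediate and will be used freely.
\begin{itemize}
\item Both norms decrease with $\Lambda$, and change by a bounded factor when $\Lambda$ does. Up to constants they are algebra norms, and $|c|_S\lesssim|c|_T$.
\item The shift $c(n)\mapsto c(n+h)$, $|h|\lesssim\Lambda$, is bounded on the range $n+h\ge n/2$.
\item If $c$ is supported in $n\lesssim\Lambda$, then $|c|_{T(\Lambda)}\lesssim\sup n|c(n)|$.
\item A bounded sequence with a bounded holomorphic extension to $|n|\ge C\Lambda$ is bounded in $S(\Lambda)$.
\end{itemize}

\subsection*{Symbols}
Given $1\le M\le L$, we call \emph{tail} the modes $|n|>M$. A symbol of degree $q$ is a symmetric function $f(n_1,\dots,n_q)$ of $q$ tail indices. A \emph{line} is a family of points
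$$\big(\pm(n+m),\mp n,n_3,\dots,n_q\big),\qquad n>M,$$
with $m\ge0$ and $n_3,\dots,n_q$ fixed. We call $n$ the parameter, $m$ the offset and $\Lambda=\max(L,m,|n_3|,\dots,|n_q|)$ the scale. The line is \emph{diagonal} if $m=0$. We set
$$|f|=\sup|f(n_1,\dots,n_q)|+\sup_{\rm lines}|f|_{T(\Lambda)} .$$

\subsection*{Hamiltonians}
A \emph{domain} $\cD$ consists of $M$, $L$, numbers $\xi_n\ge0$, $b_n>0$ for $n\le M$, and $\rho,w>0$. It determines the radii $R_n=e^w(\xi_n+b_n)^{1/2}$, the polydisc
$$|J_n-\xi_n|<b_n\quad(n\le M),\qquad\Big|\varpi-\sum_{n\le M}J_n\Big|<\rho^2,$$
and the set $\cV(\cD)$ of those $(v,\varpi)\in\ell^1\times\C$ for which $(J,\varpi)$ is in the polydisc, $|v_{\pm n}|<R_n$ for $n\le M$, and $\sum_{|n|>M}|v_n|<\rho$. The variable $\varpi$ will eventually be set equal to $P(v)$. It is held fixed in brackets and in derivatives with respect to $J$.

For an integer vector $k=(k_n)_{n\le M}$ let $v^k=\prod v_n^{k_n^+}v_{-n}^{k_n^-}$, $|k|=\sum|k_n|$ and $\fm(k)=\sum nk_n$. We consider translation invariant Hamiltonians
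\begin{equation}\label{ham}
f=\sum_{k,q}v^k\sum_{n_1+\dots+n_q=-\fm(k)}f_{k,q}(J,\varpi;n_1,\dots,n_q)\,v_{n_1}\cdots v_{n_q},
\end{equation}
whose symbols $f_{k,q}$ are holomorphic on the polydisc, and we set
\begin{equation}\label{norm}
\|f\|_\cD^p=\sum_{k,q}\Big(\sup_{J,\varpi}|f_{k,q}|\ \rho^q\prod_{n\le M}R_n^{|k_n|}\Big)^p .
\end{equation}
Then $\|\cdot\|^p_\cD$ is subadditive, and $f$ is holomorphic on $\cV(\cD)$ and bounded by $\|f\|_\cD$.

\begin{prop}\label{struc}
Let $F$ be any polynomial. For every $B$ there is $\rho_*>0$, and for every $n_0,\delta_0$ there are $b_*,w_*\in(0,1)$, such that $\|V\|\lesssim1$ on the domain with $M=L=n_0$, centre $\xi$, $b_n=b_*$, $\rho=\rho_*$, $w=w_*$, uniformly in $\xi\in\Xi$. Moreover
\begin{equation}\label{limit}
\lim_{n\to\infty}\partial_{v_n}\partial_{v_{-n}}V(v)=\int F''(\Psi(v))\,dx,\qquad v\in\T_\Xi .
\end{equation}
\end{prop}

\begin{proof}
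In the first three steps we drop the lower bound in \eqref{Xi}, so that the constants do not depend on $n_0$ and $\delta_0$. Functions of $x$ are measured in the Wiener algebra.

\step{First step: holomorphic extension of $\Psi$}
Put $\varkappa_n=\sqrt{n\kappa_n}$. On a complex $\ell^1$ neighbourhood of our compact set of sequences $\gamma$, the product formulas show that $\sqrt{\kappa_0}$, $\lambda_n-n$, $\varkappa_n^{\pm1}$ and $(\sqrt{\beta_n}-1)/\gamma_n$ are holomorphic and uniformly bounded. There we also have $|\lambda_l-\lambda_{n-1}-1|\ge|l-n|/2$. Set $X_0=-\lambda_0\sqrt{\kappa_0}$, $y_0=\sqrt{\kappa_0}$ and, for $n\ge1$ and $l\neq n$,
$$X_n=\frac{\lambda_n}n\varkappa_nv_n,\qquad y_n=-\varkappa_n\frac{v_{-n}}n,$$
$$\cK_{n-1,n}=\sqrt{\beta_n}-1,\qquad\cK_{n-1,l}=-\frac{\sqrt{\beta_n}}{\varkappa_n}\frac{v_ny_l}{\lambda_l-\lambda_{n-1}-1}.$$
For real $v=\fB(u)$, the matrix of $S^*$ in the basis $(e_n)$ is $\mathcal S+\cK$, where $\mathcal S_{nl}=\delta_{l,n+1}$. Since $\Pi^+u=-L_u1=\sum X_ne_n$, we get the inverse formula of \cite{GK},
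\begin{equation}\label{inv}
U^+:=\Pi^+u=y\,\cG X,\qquad\cG=(1-z\mathcal S-z\cK)^{-1},
\end{equation}
as an identity between power series in $z$. Here $\cG_{nl}=\Pi^+(e_l\overline{e_n})$ is $O((1+n)(1+l))$, because $\|e_n\|_{H^1}\lesssim1+n$. Let $\cG^0_{nl}=z^{l-n}{\bf1}_{l\ge n}$. The identity
$$\cG=\cG^0+z\cG^0\cK\cG^0+z^2\cG^0\cK\cG\cK\cG^0$$
and the decay of $\cK$ show that the entries of $\cG$ are in fact uniformly bounded.

The arrays $X$, $y$, $\cK$ have summable entries, and they are holomorphic functions of the three $\ell^1$ sequences $(v_n)_{n>0}$, $(v_{-n}/n)_{n>0}$ and $(\gamma_n)$. By a Neumann series, the entries of $\cG$ and the function $U^+$ extend as bounded holomorphic functions of these three sequences to a fixed complex neighbourhood. We now put $\gamma_n=v_nv_{-n}/n$, define $U^-$ by complex conjugation, and obtain an extension $U=U^++U^-$ of $\Psi$ to the complex $\delta$-neighbourhood of $\T_\Xi$ in $\ell^1$, for some $\delta=\delta(B)$.

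\step{Second step: the Hessian at high frequency}
By the form of the variables and Cauchy's estimate, after decreasing $\delta$,
$$\partial_{v_{-n'}}U^+=O(1/n'),\qquad\partial_{v_n}\partial_{v_{-n'}}U^+=O(1/n')\qquad(n,n'>0).$$
Let $\varphi=y\cG$ and $\psi=\cG X$. They have bounded entries, and
\begin{equation}\label{dU}
dU^+=(dy)\psi+\varphi\,dX+z\varphi(d\cK)\psi .
\end{equation}
The equation $\varphi=y+z\varphi(\mathcal S+\cK)$ gives $\varphi_l=z\varphi_{l-1}+O(|v_{-l}|/l)$. Hence $\varphi_l=z^lg+O(1/l)$ for some function $g=g(v)$. Since $l|l-n|\ge n/2$ for $l\neq n$, we have
$$\varkappa_n=1+O(1/n),\qquad\sum_{l\ne n}\frac{|y_l|}{|l-n|}=O(1/n).$$
Differentiating through $\gamma_n$ also produces a factor $1/n$. Thus \eqref{dU} gives $\partial_{v_n}U^+=z^ng+O(1/n)$. With $\tilde g$ the corresponding function for $U^-$, the chain rule yields
\begin{equation}\label{toep}
\partial_{v_n}\partial_{v_{-n'}}V=\int F''(U)\,g\tilde g\,z^{n-n'}dx+O\Big(\frac1{\min(n,n')}\Big)
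\end{equation}
on the complex neighbourhood. For real $v$ one has $\varphi_l=e_l$. Letting $l\to\infty$ in the eigenvalue equation gives $-i\partial_xg=ug$ and $\|g\|_{L^2}=1$. So $g\tilde g=|g|^2=1$, which proves \eqref{limit}.

\step{Third step: points of finite support}
Suppose that the complex point $v$ is supported in $|j|\le d$, and let $n,n'>d+1$. Then $\psi_l=0$ and $\varphi_l=z^lg$ for $l>d$. Put
$$\alpha(n)=\varkappa_n-\sum_{l\le d}\frac{y_l\psi_l}{\varkappa_n(\lambda_l-n)},\qquad
\alpha'(n)=-\frac{\varkappa_n}n+z\sum_{l<d}\varphi_l\,\partial_{v_{-n}}\cK_{ln}.$$
By \eqref{dU}, $\partial_{v_n}U^+=z^ng\alpha(n)$, $\partial_{v_{-n}}U^+=0$, and
$$\partial_{v_n}\partial_{v_{-n'}}U^+=
\begin{cases}z^{n-n'}\alpha(n)\alpha'(n')&n>n',\\
\varkappa_n\alpha'(n)+n^{-1}\partial_{\gamma_n}U^+&n=n',\\
0&n<n'.\end{cases}$$
In $\varkappa_n$, $\alpha(n)$, $\alpha'(n)$ and $\partial_{\gamma_n}U^+$, the integer $n$ enters only through $1/n$ and denominators $n-\lambda_l$, $n-\lambda_l-1$ with $l\le d$. These quantities therefore extend holomorphically to $|n|\ge Cd$, where they are respectively $1+O(1/n)$, $1+O(1/n)$, $O(1/n)$ and $O(1)$. Consequently, for $n-n'=\pm m$ fixed, $\min(n,n')$ times the remainder in \eqref{toep} is bounded in $S(\max(d,m))$.

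\step{Fourth step: conclusion}
Expand $V$ in powers of the modes $|n|>n_0$. On a line, the symbol of degree $q$ is $1/q!$ times a derivative of \eqref{toep} of order $q-2$, in directions supported in $|j|\le\Lambda$. By Cauchy's formula with radius $\delta/(2q)$ in each direction and the previous steps, its norm is $O((2e/\delta)^q)$. We take $\rho_*=\delta/10$. Since $\xi_n\ge\delta_0$ for $n\le n_0$, the first $n_0$ modes have holomorphic polar coordinates, and the Fourier coefficients in their angles decay exponentially. So \eqref{norm} is bounded if $w_*$ and $b_*$ are small.
\end{proof}

From now on $n_0$ is so large, given $B$, that $\sum_{n>n_0}(n\xi_n)^{p/2}\le\rho_*^p/100$ on $\Xi$. By choosing first $B$, then $n_0$, then $\delta_0$, we can make $\mu(\Xi)$ as close to one as we wish.

\section{Some deterministic results}\label{secdet}
A \emph{generator} is a Hamiltonian $\chi$ of the form \eqref{ham} whose terms have $q\le3$ and $|k|\le K$, where $KM\le L$. We define $\gen\chi_\cD$ by \eqref{norm}, with the norm of a symbol $c$ replaced by
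$$\gen c=\sup|c(n_1,\dots,n_q)|+\sup_{\rm lines}|(1+m)\,n\,c|_{T(\Lambda)}.$$
Let $\cD^t$ be obtained from $\cD$ by multiplying $b_n$ and $\rho$ by $e^{-t}$ and replacing $w$ by $w-t$. In this section the exponents $c_0$ are absolute. The main estimate is the following.

\begin{prop}\label{lie}
Assume that $b_n\ge\rho^2$ and $0<\Delta<w/2<1$. Let $\chi$ be a generator and ${\rm ad}\,f=\{f,\chi\}$. Then $\|f\chi\|_\cD\lesssim L\|f\|_\cD\gen\chi_\cD$ and
$$\frac1{j!}\|{\rm ad}^jf\|_{\cD^{2\Delta}}\le\mathfrak e^j\|f\|_\cD\quad(j\ge1),\qquad
\mathfrak e=\frac{CL^{c_0}}{\Delta^2\rho^2}\gen\chi_\cD .$$
On $\cV(\cD^\Delta)$ we have $|\partial_\varpi\chi|\le\mathfrak e$, and the field $Y=X_\chi$, computed at fixed $\varpi$, satisfies
\begin{equation}\label{field}
\begin{gathered}
|Y_{\pm n}|\le\mathfrak eR_n\ \ (n\le M),\qquad\sum_{|n|>M}|Y_n|\le\mathfrak e\rho,\qquad\sup_n|dJ_n[Y]|\le\mathfrak e\rho^2,\\
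\|Y\|_{H^\sigma}\le\mathfrak e(K+4)^\sigma\|v\|_{H^\sigma}\qquad(\sigma\ge0).
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
Let $f$ and $c$ be symbols of the two Hamiltonians, normalized by $|f|=\gen c=1$. The arguments of $c$ add up to a fixed number $-\fm$ with $|\fm|\le L$. Either they have the same sign and are at most $L$, or they lie on a line, whose third index (if any) is at most $m+L$. Hence
\begin{equation}\label{cb}
|c(n_1,\dots)|\max|n_i|\lesssim L,\qquad|c(n_1,n_2,n_3)|\max|n_i|\min|n_i|\lesssim L^2 .
\end{equation}
To estimate a symmetrized symbol it suffices to consider each position of the two moving indices of a line. We denote its parameter, offset and scale by $n,m,\Lambda$.

\step{First step: products}
Consider $f({\bf a})c({\bf b})$. If both moving indices belong to ${\bf a}$, or both to ${\bf b}$, the $T$ norm is $O(1)$. If they are separated, the constraint on the sum of ${\bf b}$ leaves only one value of $n$. It is at most $3\Lambda$, and there $|c|\lesssim L/n$. So the product symbol has norm $O(L)$. Also $v^kv^l=J^\alpha v^{k+l}$ for some $\alpha$, and $|J_n|\le R_n^2$. This proves the product estimate.

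\step{Second step: contraction of a tail index}
The tail part of the bracket has the symbols
$$h=f({\bf a},\ell)\,\ell\,c(-\ell,{\bf b})\,{\bf1}_{|\ell|>M},\qquad\ell=\fm+\textstyle\sum{\bf b},$$
multiplied by the two degrees. We claim that $|h|\lesssim L^3$. The supremum is $O(L)$ by \eqref{cb}. If both moving indices are in ${\bf a}$, then $\ell c$ is constant and $f$ runs on a line of scale at most $3\Lambda$. If both are in ${\bf b}$, then $\ell=\fm\pm m$ is constant and we write $\ell c=\frac\ell{1+m}\cdot\frac1n\cdot(1+m)nc$.

Suppose finally that they are separated. By symmetry, ${\bf b}$ contains the positive one, $x\in\{n,n+m\}$. Then $\ell=x+m'$ with $m'=\fm+j$, where $j$ is the other index of ${\bf b}$, or zero if there is none. For $n>2|m'|+2M$, both $f$ and $c$ run on lines of scale $O(\Lambda)$, whose parameters are shifts of $n$ by $O(\Lambda)$ and exceed $n/2$. The line of $c$ has offset $|m'|$ and parameter $n_c=\min(x,\ell)$, and
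$$\ell c=\Big(\frac1{1+|m'|}+\frac{C'}{n_c}\Big)\cdot(1+|m'|)n_cc$$
with a constant $0\le C'\le1$. On this range $h$ is therefore bounded in $T(\Lambda)$, and its limit is $t=O(1/(1+|m'|))$. For $n\le2|m'|+2M$ we have $n|t|\lesssim L$. If $c$ has degree two, then $n\lesssim L$ and $n|h|\lesssim L^2$. If it has degree three, then $n\lesssim L\min(x,|j|)$, while $|\ell c|\lesssim L^2/\min(x,|j|)$ by \eqref{cb}. The claim follows.

\step{Third step: iterated brackets}
For two terms $fv^k$ and $cv^l$, the contribution of a mode $n\le M$ to the bracket is
$$in\big(k_nf\,\partial_{J_n}c-l_nc\,\partial_{J_n}f+(k_n^+l_n^--k_n^-l_n^+)J_n^{-1}fc\big)v^kv^l .$$
The last term occurs only when $J_n$ divides $v^kv^l$, and then costs $R_n^{-2}\lesssim\rho^{-2}$. Let $\Delta\le t<t+t'\le2\Delta$. In passing from $\cD^t$ to $\cD^{t+t'}$, a factor $|k|$ or $q$ coming from $f$ costs $O(1/t')$, and $\partial_{J_n}f$ costs $O(1/(t'\rho^2))$. Each term contains only one of these. Moreover $|l|\le K$, and $\partial_{J_n}c$ costs $O(1/(\Delta\rho^2))$. By the first two steps,
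$$\|\{f,\chi\}\|_{\cD^{t+t'}}\lesssim\frac{L^{c_0}}{t'\Delta\rho^2}\|f\|_{\cD^t}\gen\chi_\cD .$$
We apply this $j$ times with $t'=\Delta/j$ and use $j^j\le e^jj!$.

\step{Fourth step: the vector field}
The bound on $\partial_\varpi\chi$ and the first line of \eqref{field} follow by termwise differentiation from Cauchy's estimate and \eqref{cb}. Here we use that the differentiated tail index is determined by the other ones, and that for $n\le M$ the bracket with $J_n$ only multiplies a term by $-ink_n$. For the second line, the term $inv_n\partial_{J_{|n|}}\chi$ of $Y_n$ is harmless. Every other term is a product of at most $K+3$ variables whose indices add up to $n$, so one of them is at least $|n|/(K+3)$ in modulus. We apply Young's inequality, measuring this variable in $H^\sigma$ and the others by their radii. The two missing radii cost $\rho^{-2}$.
\end{proof}

The next lemma allows us to take modes out of the tail.

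\begin{lem}\label{transfer}
Let $\cD,\cD'$ be domains with $M\le M'$, $L\le L'$, $w'\le w$,
$$|\xi'_n-\xi_n|+b'_n\le b_n\quad(n\le M),\qquad(\rho')^p+2\sum_{M<n\le M'}(R'_n)^p\le\rho^p .$$
Then $\cV(\cD')\subset\cV(\cD)$ and $\|f\|_{\cD'}\le\|f\|_\cD$.
\end{lem}

\begin{proof}
The inclusion is clear, and $R'_n\le R_n$ for $n\le M$. Freezing some arguments of a symbol at values $M<|n|\le M'$ does not increase its norm, because $M'\le L'$. A term of degree $q$ therefore contributes, in place of $\rho^{pq}$, at most
$$\sum_i\binom qi^p\Big(2\sum_{M<n\le M'}(R'_n)^p\Big)^i(\rho')^{p(q-i)}\le\rho^{pq}.\qedhere$$
\end{proof}

\section{Estimates for the averaged Hamiltonian}\label{sectwist}
We write $\partial_n=\partial/\partial J_n$, and $|x|$ for the $\ell^2$ norm. The following proposition is the only place where \eqref{hyp} is used.

\begin{prop}\label{twist}
Let $\e$ be small and $N\ge1$ an integer. Let $\bk$ be a finitely supported integer sequence with $\sum n\bk_n=0$, which has at least one nonzero entry in $[1,N]$ and at most four beyond $N$. Set $x_n=n\bk_n$. Then there is a vector $y$ supported in $[1,CN]$, with $\|y\|_{\ell^1}\lesssim N\|\bk\|_{\ell^1}$, such that
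$$-\sum_{n,j}y_jx_n\,\partial_n\partial_j\big(H_2+H_4+\e\av V+\mathcal E\big)(J)\ge\frac12$$
whenever $J\in\Xi$ and the Hessian of the real function $\mathcal E$ at $J$ has the form
\begin{equation}\label{Eform}
\alpha_n+\alpha_j+c\,\delta_{nj}+\sB_{nj},\qquad|c|+\max(n,j)|\sB_{nj}|\le\e^{3/2}.
\end{equation}
\end{prop}

We need two lemmas.

\begin{lem}\label{hess}
Let $\|f\|_\cD<\infty$, $g=\av f$ and $h=\min(\rho^2,\min b_n)$. Consider complex points for which $(J,\varpi)$ is in the polydisc with halved radii and $\sum_{n>M}|nJ_n|^{1/2}\le\rho/16$. There the limits $t=\lim\partial_ng$, $t_j=\lim_n\partial_n\partial_jg=\partial_jt$ and $t_\infty=\lim t_j$ exist, and
\begin{equation}\label{hessf}
\partial_n\partial_jg=t_n+t_j-t_\infty-\tfrac12t_\infty\delta_{nj}+\sB_{nj},\qquad
|t_\infty|+\max(n,j)|\sB_{nj}|\lesssim\frac M{h^2}\|f\|_\cD .
\end{equation}
Moreover $t=\lim\av{\partial_{v_n}\partial_{v_{-n}}f}$.
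\end{lem}

\begin{proof}
Let $\|f\|_\cD=1$. The bound on diagonal lines gives, for $n>M$,
$$\partial_ng+J_n\partial_n^2g=\av{\partial_{v_n}\partial_{v_{-n}}f}=t+O(\rho^{-2}n^{-1})$$
on the full polydisc and for $\sum_{l>M}|J_l|^{1/2}\le\rho/4$, with $t=O(\rho^{-2})$ holomorphic. We differentiate in $J_j$ by Cauchy's estimate. Since $|J_n|\le\rho^2/n$, we get
$$(1+\delta_{nj})\partial_n\partial_jg=\partial_jt+O(Mh^{-2}n^{-1}).$$
For $n\le M$ this holds trivially. By the symmetry of the Hessian, $t_n-t_j=O(Mh^{-2}/\min(n,j))$, so $t_n=t_\infty+O(Mh^{-2}/n)$. Using the last display with $n\ge j$ gives \eqref{hessf}.
\end{proof}

For a finitely supported real $x$, put $\sigma_i=\sum_{n\ge i}x_n/n$. Then
\begin{equation}\label{Aform}
x\cdot\sA x=\sum_i\sigma_i^2,\qquad\sum_nx_n=\sum_i\sigma_i,\qquad\sum_n(x_n/n)^2\le4\,x\cdot\sA x .
\end{equation}

\begin{lem}\label{compact}
For $f=V$ and $J\in\Xi$, the number $t_\infty$ in \eqref{hessf} is bounded below by a positive constant. For every $\delta>0$ there is $C_\delta$, independent of $J$, such that
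$$|x\cdot\sB x|\le\delta|x|^2+C_\delta\,x\cdot\sA x .$$
\end{lem}

\begin{proof}
By \eqref{limit}, $t=\av{\int F''(\Psi)}$. Applying the same fact to the polynomial $F''$ gives $t_\infty=\av{\int F''''(\Psi)}$. This is continuous on $\Xi$. It is positive by \eqref{hyp}, because $\Psi(v)$ is not constant when $J_1>0$.

Suppose first that $J$ is supported in $[1,d]$, and let $d<j<n$. By translation invariance, $\av V$ is the average of $F(U)$ evaluated at $z=1$. For $v$ supported in the modes $1,\dots,d,j,n$, formula \eqref{inv} at $z=1$ reads
$$U^+=y(1-\cG^0\cK)^{-1}\cG^0X,$$
and the matrix to be inverted may be restricted to the indices $0,\dots,d,j,n$. All entries depend on $j$ and $n$ only through $1/j$, $1/n$ and $1/(n-j)$, holomorphically near the origin. When $v_{\pm j}=v_{\pm n}=0$ the matrix is invertible and independent of $j,n$. Hence, for $j$ and $n-j$ large,
$$\partial_n\partial_j\av V(J)=\Theta\Big(\frac1j,\frac1n,\frac1{n-j}\Big),\qquad t_j=\Theta\Big(\frac1j,0,0\Big),$$
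where $\Theta$ is holomorphic near the origin, uniformly in $J$ for fixed $d$. Taylor's formula gives
$$\sB_{nj}=\frac c n+\frac{c'}{n-j}+O_{d,\delta}(n^{-2}),\qquad\delta\le j/n\le1-\delta .$$
Since $|n\sB_{nj}|\lesssim1$ and $\delta$ is arbitrary, $c'=0$ and $|c|\lesssim1$.

For general $J\in\Xi$, Lemma~\ref{hess} applies at $\Pi_dJ+\zeta(J-\Pi_dJ)$ for $\zeta$ in a complex disc whose radius tends to infinity with $d$. By the Schwarz lemma, $|\sB_{nj}(J)-\sB_{nj}(\Pi_dJ)|\le\delta/\max(n,j)$ for $d$ large.

Thus $\sB-c\sA$ is the sum of three matrices. The first is supported in $n,j\le n_1$, where $n_1\ge1/\delta$ depends only on $\delta$. The second has entries $O(\delta/\max(n,j))$. The third has entries $O(1/\max(n,j))$ and is supported where $\max(n,j)>n_1$ and $\min(n,j)/\max(n,j)\notin[\delta,1-\delta]$. The first is controlled by \eqref{Aform}. The other two have norm $O(\sqrt\delta)$ on $\ell^2$, by Schur's test with the weight $n^{-1/2}$.
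\end{proof}

\begin{proof}[Proof of Proposition~\ref{twist}]
We shall choose $y$ with $\sum y_j=0$. Since also $\sum x_n=0$, terms of the form $\alpha_n+\alpha_j$ do not contribute. By the two lemmas, what remains of minus the Hessian is a matrix
$$\sT=2\sA+\e c_1{\rm Id}+\e\sB',\qquad|\sB'_{nj}|\lesssim1/\max(n,j),$$
which for small $\e$ satisfies $x'\cdot\sT x'\ge\mathcal Q(x'):=x'\cdot\sA x'+c_2\e|x'|^2$ for all $x'$, with a fixed $c_2>0$.

Let $\Gamma$ be a large integer. One of the five intervals $(\Gamma^iN,\Gamma^{i+1}N]$, $0\le i\le4$, does not meet the support of $\bk$. Call it $(l,\Gamma l]$ and split $x=x'+x''$, with $x'\ne0$ supported in $[1,l]$ and $x''$ beyond $\Gamma l$. Let $y$ be equal to $x'$, except for the additional entry $y_{\Gamma l}=-\sum x'_n$. By \eqref{Aform} and the Cauchy-Schwarz inequality,
$$|(y-x')\cdot\sT x'|\lesssim\frac{(\sum x'_n)^2+\e\|x'\|_{\ell^1}^2}{\Gamma l}\lesssim\frac{\mathcal Q(x')}\Gamma .$$
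The vector $\sA x''$ is constant on $[1,\Gamma l]$, so $y\cdot\sA x''=0$. Also $y\cdot x''=0$. The remaining cross term is bounded by
$$\e|y\cdot\sB'x''|\lesssim\e\|x'\|_{\ell^1}\sum_{n>N}|\bk_n| .$$
Here and below, the entries of $\bk$ beyond $N$ are counted with multiplicity, so that the hypothesis reads $\sum_{n>N}|\bk_n|\le4$. Since the $\bk_n$ are integers,
$$\e\|x'\|_{\ell^1}\le\e\sum_{n\le l}n\bk_n^2\le\sqrt\e\sum_{n\le l}(1+\e n^2)\bk_n^2\lesssim\sqrt\e\,\mathcal Q(x').$$
For $\Gamma$ large and $\e$ small we obtain $y\cdot\sT x\ge\mathcal Q(x')/2$. Finally $x'\cdot\sA x'$ is a positive integer by \eqref{Aform}.
\end{proof}

\section{The iteration}\label{seciter}
Fix $\Xi$, and let $\e$ be small depending on it. We set $r_0=\e^{1/20}$, $w_0=w_*$ and
\begin{gather*}
\theta_\nu=r_\nu^{1/1000},\qquad r_{\nu+1}=\theta_\nu r_\nu,\qquad M_\nu=r_\nu^{-1/(10a)},\qquad L_\nu=M_\nu^4,\\
b_{\nu,n}=r_\nu^2n^{-2a},\qquad\rho_\nu=r_\nu^{1.1},\qquad\eta_\nu=\e^{3/4}r_\nu^{4.35},\\
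\Delta_\nu=1/\log(1/r_\nu),\qquad K_\nu=\Delta_\nu^{-3},\qquad w_{\nu+1}=w_\nu-3\Delta_\nu .
\end{gather*}
Then $w_\nu\ge w_*/2$, and $b_{\nu,n}\ge\rho_\nu^2$ for $n\le M_\nu$. Moreover
\begin{equation}\label{tail}
\sum_{|n|>M_\nu}n^2|v_n|\ll\rho_\nu\qquad\text{on bounded subsets of }H^{s-1}.
\end{equation}
Let $\ell_{\nu,n}$ be the largest power of two not exceeding $b_{\nu,n}/8$. A \emph{cell} of generation $\nu$ is a set of actions defined by $i_n\ell_{\nu,n}\le\xi_n<(i_n+1)\ell_{\nu,n}$ for $n\le M_\nu$, with integers $i_n\ge0$. Once a centre is chosen in a cell, the above parameters define a domain $\cD_\nu$. We let $\cD^+_{\nu+1}$ be $\cD_{\nu+1}$ with $(b,\rho,w)$ replaced by $(4b_{\nu+1},2\rho_{\nu+1},w_\nu-\Delta_\nu)$.

\begin{prop}\label{kam}
In each generation there are finitely many \emph{good} cells, each with a centre in $\Xi$ and contained in a good cell of the previous generation. The points of $\Xi$ which belong to a good cell of every generation have measure at least $\mu(\Xi)-C/M_0$. On each good cell there is a real Hamiltonian
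$$H^{(\nu)}=H_2+H_4+\sum_{i<\nu}W_i+\cR_\nu,\qquad\|\cR_\nu\|_{\cD_\nu}\le\eta_\nu,\qquad H^{(0)}=H,$$
and the following holds along nested good cells.
\begin{enumerate}
\item[(a)] $W_\nu$ contains only terms with $k=0$ and $q\le2$, relative to $M_{\nu+1}$. Its norm is at most $\eta_\nu$ on $\cD_{\nu+1}$ enlarged to the radii $16b_{\nu+1}$, $4\rho_{\nu+1}$.
\item[(b)] There is a real generator $\chi_\nu$, with $K=K_\nu$ and $\gen{\chi_\nu}_{\cD^+_{\nu+1}}\le\eta_\nu r_\nu^{-2.01}$. Its flow $\phi_\nu^t$ at fixed $\varpi$ maps $\cV(\cD_{\nu+1})$ into $\cV(\cD_\nu)$ for complex $|t|\le r_\nu^{-0.1}$. We have $H^{(\nu+1)}=H^{(\nu)}\circ\phi_\nu^1$ when $v\in H^1$ and $\varpi=P(v)$.
\item[(c)] When $\varpi=P$, $\av{H^{(\nu+1)}}=\av{H^{(\nu)}}+\av{E_\nu}$, with $\|E_\nu\|_{\cD_{\nu+1}}\le\e^{3/2}r_\nu^{4.47}$.
\end{enumerate}
\end{prop}

\begin{proof}
All cells of generation zero which meet $\Xi$ are good. Proposition~\ref{struc}, Lemma~\ref{transfer} and the choice of $n_0$ give $\|\e V\|_{\cD_0}\lesssim\e\ll\eta_0$.

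Fix a good cell $\mathcal C$ of generation $\nu$. We drop the index $\nu$ and use primes for $\nu+1$. We write $X\la Y$ for $X\lesssim(M')^{c_0}Y$ with an absolute exponent $c_0$. Only finitely many such exponents occur, and none depends on $a$, $A$ or $s$. We fix $a$ so large that all these factors are below $\theta^{-1/100}$ for small $\e$. Set
$$d_0=\theta^{1.8}r^2,\qquad N=\lceil d_0^{-1/(2s)}\rceil .$$
Since $s\ge50a^2$ we have $N^{2a+2}\le M$. Hence
\begin{equation}\label{small}
\xi_n\ll Md_0n^{-2a}\qquad(n>N,\ \xi\in\Xi).
\end{equation}

\step{First step: the terms which can wait}
We introduce two domains $\cD^\flat$ and $\cD^\sharp$ with parameters $M',L,w$. For $n\le N$ they have the same discs as $\cD$, and for $N<n\le M'$ their discs are centred at zero. In $\cD^\flat$ we take $b^\flat_n=b_n/2$ for $N<n\le M$, and $R^\flat_n=\rho^\flat=(3M')^{-1/p}\rho$ for $M<n\le M'$. In $\cD^\sharp$ we take $b^\sharp_n=Md_0n^{-2a}$ and $\rho^\sharp=4\rho'$. Lemma~\ref{transfer} gives $\|\cR\|_{\cD^\flat}\le\eta$, and
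\begin{equation}\label{ratio}
R_n^\sharp/R_n^\flat\la\theta^{0.9}\quad(N<n\le M'),\qquad\rho^\sharp/\rho^\flat\la\theta^{1.1}.
\end{equation}
By \eqref{small}, $\cD^\sharp$ contains the domain with radii $16b'$, $4\rho'$ centred at any point of $\mathcal C\cap\Xi$. It does not depend on the choice of this point.

Split $\cR=W+\cR^w+\cR^a$. Here $W=W_\nu$ collects the terms with $k=0$ and $q\le2$, which gives (a). The part $\cR^w$ collects the terms with
$$q\ge4,\qquad\text{or}\qquad q+\sum_{n>N}|k_n|\ge5,\qquad\text{or}\qquad|k|>K .$$
By \eqref{ratio}, for any choice of the new centre,
\begin{equation}\label{wait}
\|\cR^w\|_{\cD^+}\la(\theta^{4.4}+\theta^{4.5}+e^{-K\Delta})\eta\la\theta^{4.4}\eta .
\end{equation}

\step{Second step: diagonal lines}
In $\cR^a$ we have $|\fm(k)|\le KM'\le L$. For given $k$, a diagonal line therefore has scale $L$, and it corresponds to a sum
$$v^k\sum_{n>M'}c(n)J_n\qquad\text{or}\qquad v^kv_{-\fm(k)}\sum_{n>M'}c(n)J_n,\qquad c(n)=t+b(n)/n .$$
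We replace $t\sum_{n>M'}J_n$ by $t(\varpi-\sum_{n\le M'}J_n)$. This does not change the Hamiltonian when $\varpi=P$, and the new term has the same weight in \eqref{norm}. Next, for $n>L'$ we keep only the polynomial part of $b(n)$ and move the remainder to $\cR^w$. From now on norms are taken with $L'$ in place of $L$. The remainder then gains the factor $(L/L')^A=\theta^6$, so \eqref{wait} still holds. Both operations affect the other lines only at parameters $n\le L$, which costs a factor $O(L)$.

Now $nc(n)$ is a polynomial in $L/n$ for $n>L'$. Thus on diagonal lines the symbols of $\cR^a$ remain bounded in $T(L')$ after multiplication by $n$, up to a factor $O(L')$. Let $\mathsf a_{k,q}$ be the number in parentheses in \eqref{norm} for $\cR^a$ on $\cD^\sharp$, with this last norm added to the norm of the symbol. These numbers depend only on $\mathcal C$, and
\begin{equation}\label{akq}
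\sum_{k,q}\mathsf a_{k,q}^p\la\eta^p .
\end{equation}

\step{Third step: the frequencies}
Split $Z=H_2+H_4+\sum_{i\le\nu}W_i$ as $Z^0+Z^2+Z^4$, according to the degree in the new tail. Only $H_4$ contributes to $Z^4$. Its symbol lives on paired indices and is a multiple of $1/\max$, so $\|Z^4\|_{\cD^+}\lesssim(\rho')^4$. Let $\Omega_n(J,\varpi)$ be $\partial_n(Z-H_2)$ at zero tail, and put
$$d_\bk=\sum_n\bk_n(n^2+n\Omega_n).$$
Let $\xi\in\mathcal C\cap\Xi$ be a candidate for the new centre. A star denotes evaluation at $J=\Pi_{M'}\xi$, $\varpi=\sum_{n\le M'}\xi_n$. We claim that on the polydisc of $\cD^+$
\begin{equation}\label{freq}
\begin{gathered}
|\Omega_n|\lesssim1,\qquad|(\Omega_n)_{n>M'}|_{T(L')}\lesssim1,\qquad|\Omega_n-\Omega_n^*|\la(r')^2,\\
\|\partial_jZ^2\|_{\cD^+}\la r^{-0.06}(\rho')^2\qquad(j\le M'),
\end{gathered}
\end{equation}
and that, for some $t$ and uniformly as $\e\to0$,
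\begin{equation}\label{freq2}
n\Omega_n^*=nt-2\sum_{j\le M'}\xi_j+o(1)\qquad(n>N).
\end{equation}
For the contribution of $H_4$ this follows from $\partial_nH_4=-2\sum_jJ_j/\max(n,j)$. Next write $W_i=W_i^0+\sum_{n>M_{i+1}}\Omega^i_nJ_n$. By (a), $|W_i^0|\le\eta_i$ and $|\Omega^i|_T\lesssim\eta_i\rho_{i+1}^{-2}\le r_i^{2.14}$. On the polydisc of $\cD^+$ the variables of $W_i$ stay within half of the polydisc in (a), and $\sum_{M_{i+1}<n\le M'}|J_n|\le\rho_{i+1}^2$. Each variable varies by $\la(r'/r_{i+1})^2$ times its radius, which we take to be $\rho_{i+1}^2$ for $n>M_{i+1}$. Cauchy's estimate shows that the first derivatives of $W_i$ are $O(r_i^{2.14})$ and oscillate by $\la r_i^{0.1}(r')^2$. It also gives
$$|\partial_j\Omega^i|_T\lesssim\eta_i\rho_{i+1}^{-4}\le r_i^{-0.06},\qquad\partial_nW_i=\lim_l\Omega^i_l+O(M_{i+1}r_i^{2.14}/n).$$
Summing over $i\le\nu$ proves the claim.

\step{Fourth step: choice of the good cells}
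The \emph{harmonic} $\bk$ of a monomial is defined by letting $\bk_n$ be the exponent of $v_n$ minus that of $v_{-n}$. Every monomial of $\cR^a$ has $\bk\ne0$, $\sum n\bk_n=0$ and $\sum_{n>N}|\bk_n|\le4$. Call it \emph{far} if its tail indices, in some order, lie on a line with offset $m\ge1$ at a parameter $n>L'$. Call it \emph{near} otherwise. Since $q\le3$ and $|\fm(k)|\le L'$, a near monomial is on a diagonal line or has all its indices at most $3L'$. Hence the near monomials with given $k$ have $\la1$ distinct harmonics, all supported in $[1,3L']$. We claim that for each of them
\begin{equation}\label{anti}
\mu\{\xi\in\mathcal C\cap\Xi:\ |d^*_\bk|<hd_0\}\la h\,\mu(\mathcal C),\qquad0<h\le1 .
\end{equation}

Suppose first that $\bk$ is supported beyond $N$. It then expresses a relation $n_1=n_2+n_3$, or $n_1=n_2+n_3+n_4$, or $n_1+n_2=n_3+n_4$. In the first two cases $|\sum n^2\bk_n|\ge2N^2$. In the third, $\sum\bk_n=0$ and $|\sum n^2\bk_n|=2|n_1-n_3||n_1-n_4|\ge2$. By \eqref{freq2}, $|d_\bk^*|\ge1$ in all cases.

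Otherwise we use Proposition~\ref{twist}. The average of $\cR^w+\cR^a$ has degree at least four in the tail, and derivatives in $\varpi$ cancel because $\sum n\bk_n=0$. Hence, by (c),
$$d^*_\bk=\sum_nn\bk_n\,\partial_n\big(H_2+H_4+\e\av V+\mathcal E\big)(\Pi_{M'}\xi),\qquad\mathcal E(J)=\sum_{i<\nu}\av{E_i}(J,P).$$
Lemma~\ref{hess} and \eqref{tail} show that $\mathcal E$ satisfies \eqref{Eform}, since
$$\sum_iM_{i+1}\rho_{i+1}^{-4}\|E_i\|\le\e^{3/2}\sum_ir_i^{0.06}\ll\e^{3/2}.$$
So $d_\bk^*$ has derivative at most $-1/2$ in a fixed direction $y$, throughout the convex set $\mathcal C\cap\Xi$. On each line parallel to $y$, the set in \eqref{anti} is thus an interval of parameters of length at most $4hd_0$. The supremum of an integrable density on a line is at most its total variation there. Conditionally on $\mathcal C$, the $\xi_j$ with $j\le CN$ are independent truncated exponential variables. Their densities have total variation $\lesssim j^{2s}+1/\ell_{\nu,j}\la1/d_0$. The conditional probability is therefore $\la hd_0\|y\|_{\ell^1}/d_0\la h$, which proves \eqref{anti}.

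Let $D_k(\xi)$ be the maximum of $1$ and of $d_0/|d_\bk^*|$ over the near harmonics with given $k$. By \eqref{anti}, $\int_{\mathcal C\cap\Xi}D_k^{1/2}d\mu\la\mu(\mathcal C)$. Since $30p=1/2$, Markov's inequality and \eqref{akq} give
\begin{equation}\label{good}
\sum_{k,q}\big(\mathsf a_{k,q}D_k(\xi)^{30}\big)^p\la\eta^p
\end{equation}
on $\mathcal C\cap\Xi$, outside a set of measure $\mu(\mathcal C)/M'$. A cell of generation $\nu+1$ in $\mathcal C$ is declared good if it contains a point of $\Xi$ satisfying \eqref{good}, and such a point is taken as its centre. Summing over the cells and the generations gives the measure estimate.

\step{Fifth step: the homological equation}
We obtain $\chi$ by multiplying each monomial of $\cR^a$ by
$$\frac1{id_\bk}\quad\text{if it is far},\qquad\frac1{id^*_\bk}\sum_{j=0}^{29}\Big(1-\frac{d_\bk}{d^*_\bk}\Big)^j\quad\text{if it is near}.$$
It is real, since $d_{-\bk}=-d_\bk$. For near monomials \eqref{freq} gives
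\begin{equation}\label{near}
|1-d_\bk/d_\bk^*|\la(r')^2D_k/d_0=\theta^{0.2}D_k,
\end{equation}
so the multiplier is $\la D_k^{30}/d_0$.

Consider next a line with offset $m\ge1$, at $n>L'$. If $q=2$ then $m=|\fm(k)|$. If $q=3$ the third index is $j=\mp m-\fm(k)$, and $\pm m^2+j|j|=O(m(KM')^2)$. In both cases \eqref{freq} yields
$$d_\bk=\pm2m\,(n+e(n)),\qquad|e|_{S(\Lambda)}\lesssim(KM')^2\ll L' .$$
On $n>L'$ the sequence $e/n$ is small in $S(\Lambda)$. Hence
$$\frac n{n+e}=1-\frac1n\cdot\frac e{1+e/n}$$
is bounded in $T(\Lambda)$, and so is $(1+m)n/d_\bk$. On a diagonal line the multiplier is constant, and the factor $n$ was gained in the second step. This estimates the symbols of $\chi$ as required on all lines for $n>L'$. It also shows that at every point they gain the factor $1/\max|n_i|$, up to a loss $\la D_k^{30}/d_0$. Since $\max|n_i|\ge n+m$, the range $n\le L'$ costs only a power of $L'$. By \eqref{good},
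$$\gen\chi_{\cD^+}\la\eta/d_0,\qquad\text{and so}\qquad\gen\chi_{\cD^+}\le\eta r^{-2.01}.$$
Consequently the number $\mathfrak e$ of Proposition~\ref{lie} satisfies
\begin{equation}\label{esmall}
(K+4)^s\,\mathfrak e\le\e^{3/4}r^{0.13}.
\end{equation}
Together with \eqref{field} and Lemma~\ref{transfer}, this gives the mapping property in (b).

The bracket with $Z^0$ and the tail part of the bracket with $Z^2$ together multiply a monomial by $-id_\bk$. Let $\chi_{(k)}$ be the part of $\chi$ with given $k$. Then $\cR^e:=\cR^a+\{Z,\chi\}$ is the sum of three terms: the near monomials of $\cR^a$ multiplied by $(1-d_\bk/d_\bk^*)^{30}$, the term
$$-i\sum_k\sum_{j\le M'}jk_j(\partial_jZ^2)\chi_{(k)},$$
and $\{Z^4,\chi\}$. By \eqref{near}, \eqref{good}, \eqref{freq} and Proposition~\ref{lie},
\begin{equation}\label{err}
\|\cR^e\|_{(\cD^+)^{\Delta}}\la\theta^6\eta+r^{-0.06}(\rho')^2\gen\chi\la\theta^6\eta .
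\end{equation}
Here and in the next step we use Proposition~\ref{lie} with $\Delta/2$ in place of $\Delta$.

\step{Sixth step: the new Hamiltonian}
Taylor's formula in $t$ along $\phi^t$ gives (b), with $\cR'=\cR^w+\cR^e+E$ and
$$E=\sum_{j\ge1}\frac{{\rm ad}^j(\cR^w+\cR^a)}{j!}+\sum_{j\ge1}\frac{{\rm ad}^j(\cR^e-\cR^a)}{(j+1)!}.$$
By Proposition~\ref{lie} and \eqref{esmall}, $\|E\|_{\cD'}\le\e^{3/4}r^{0.12}\eta=\e^{3/2}r^{4.47}$. Since $Z$ depends only on the actions, $\av{\{Z,\chi\}}=0$, and (c) follows. Finally \eqref{wait} and \eqref{err} give $\|\cR'\|_{\cD'}\la\theta^{4.4}\eta$. Hence $\|\cR'\|_{\cD'}\le\theta^{4.35}\eta=\eta'$, which closes the induction.
\end{proof}

\section{Estimates for the transported gaussian measure}\label{secgauss}
The formal density of $\mu$ is $e^{-Q}$, where $Q$ is a constant multiple of $\sum n^{2s}J_n$. For $d\ge M_{\nu+1}$ we let $\chi_\nu^{d}(v)=\chi_\nu(\Pi_dv,P(\Pi_dv))$, using on each good cell of generation $\nu+1$ its own generator. This section proves the following statement.

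\begin{prop}\label{gauss}
{\rm(i)} The measures $\fB_*\mu$ and $\mu$ are equivalent.

{\rm(ii)} Let $\cU_\nu$ be the set of real $v$, in a fixed ball of $H^{s-1}$, whose actions lie in a good cell of generation $\nu+1$. If $\e$ is small, then for all $\nu$, $d$ and $h\ge2$,
$$\|{\bf1}_{\cU_\nu}\{Q,\chi_\nu^d\}\|_{L^h(\mu)}\le r_\nu^{0.1}h .$$
\end{prop}

Write $\mathcal L(\cA)=2+\log(1/\mu(\cA))$. The first lemma follows \cite{TV2,Tz1}.

\begin{lem}\label{yud}
Let $\Phi_t$, $0\le t\le1$, be the flow of a Hamiltonian $\chi_t$ which depends on finitely many modes and is smooth near the trajectories issued from a compact set $\cA\subset\ell^1$. Suppose that these stay in $\cU$ and that $\|{\bf1}_\cU\{Q,\chi_t\}\|_{L^h(\mu)}\le\delta h$ for all $h\ge2$. Then
$$\mathcal L(\Phi_1(\cA))\le e^{3\delta}\mathcal L(\cA).$$
This inequality is preserved under limits of maps which are uniform on $\cA$ in $\ell^1$.
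\end{lem}

\begin{proof}
We may assume $\mu(\cA)>0$. Let $m(t)=\mu(\Phi_t(\cA))$. By Liouville's theorem,
$$|m'(t)|=\Big|\int_{\Phi_t(\cA)}\{Q,\chi_t\}\,d\mu\Big|\le\delta h\,m(t)^{1-1/h}.$$
We choose $h=\mathcal L(\Phi_t(\cA))$ and apply Gronwall's lemma. For the last assertion, every neighbourhood of the compact limiting image eventually contains the approximating images.
\end{proof}

\begin{lem}\label{pair}
Fix $M\ge1$ and integers $\fm,n_3,\dots,n_q$, and let $\Lambda=M+|\fm|+\sum_{i\ge3}|n_i|$. Let
$$\mathcal Z=\sum_{n_1,n_2}c(n_1)\Big(\sum_{i=1}^qn_i|n_i|^{2s}\Big)v_{n_1}v_{n_2},$$
where the sum is over $\sum n_i=-\fm$ and $|n_1|\ge|n_2|\ge\max_{i\ge3}|n_i|$. Suppose that $|c(n_1)|\le1/|n_1|$, and that $c$ depends only on the actions and on the modes $|n|\le M$. Freeze these modes. Then the restriction of $\mathcal Z$ to a fixed ball of $H^{s-1}$ has $L^h$ norm $\lesssim h(q+|\fm|)^s\Lambda^2$ with respect to the other modes.
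\end{lem}

\begin{proof}
We have $|n_1|\le(q+|\fm|)|n_2|$. The terms with $|n_1|\le2\Lambda$ are therefore bounded by a constant times
$$(q+|\fm|)^s\Lambda^2\sum|n_1|^{s-1}|v_{n_1}|\,|n_2|^{s-1}|v_{n_2}|\le(q+|\fm|)^s\Lambda^2\|v\|_{H^{s-1}}^2 .$$
For $|n_1|>2\Lambda$ the same bound holds for the contribution of $i\ge3$, because $\Lambda^{2s+1}\le\Lambda^2|n_1|^{2s-1}$. The contribution of $i=1,2$ vanishes if $n_1+n_2=0$. Otherwise, for each sign of $n_1$, it has the form $\sum_na_ng_n\overline{g_{n+m}}$ or its conjugate. Here $m\ne0$ is fixed, all indices exceed $M$, and $|a_n|\lesssim\Lambda/n$. Given the moduli, the phases of the $g_n\overline{g_{n+m}}$ are independent and uniform. By the contraction principle we may replace $a_n$ by $\Lambda/n$. The result is a gaussian chaos of order two, whose $L^h$ norm is $O(h\Lambda)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{gauss}]
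(ii) Freeze the modes $|n|\le M_{\nu+1}$; this fixes the cell. Write the factors of $v^k$ explicitly, so that each monomial has at most $K_\nu+3$ factors, with indices adding up to zero, and a coefficient depending on the actions. The bracket with $Q$ multiplies it by a constant times $\sum n_i|n_i|^{2s}$. By \eqref{cb}, Lemma~\ref{pair} applies to the sum over the two largest indices. The remaining factors are bounded by the radii $R_n$. A remaining tail factor is $O(|j|^{1-s})$, and its sum against $j^2$ is at most $\rho_{\nu+1}$. The two missing radii cost $\rho_{\nu+1}^{-2}$. The total is $\lesssim h(K_\nu+3)^sL_{\nu+1}^{c_0}\rho_{\nu+1}^{-2}\gen{\chi_\nu}$, and we conclude as in \eqref{esmall}.

(i) The maps $\fB_t(u)=\fB(tu)/t$ join the identity to $\fB$ through symplectic diffeomorphisms commuting with translations. They form the flow of the field $Y_t=\partial_t\fB_t\circ\fB_t^{-1}$, which is real analytic in $(t,v)$ on every $H^\sigma$, $\sigma\geq0$. By Poincar\'e's lemma $Y_t=X_{\chi_t}$, with $\chi_t$ translation invariant. Let $\cA$ be compact in $H^{s-1}$. By Gronwall's lemma the flows of $\chi_t\circ\Pi_d$ converge to $\fB_t$ in $H^{s-1}$, uniformly on $\cA$. So they stay in a closed ball $\cU$ of $H^{s-1}$. Since $\cU$ is compact in $H^1$, the field $Y_t$ is holomorphic and bounded on a complex $H^1$ neighbourhood of $\cU$, uniformly in $t$.

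Expand $\chi_t$ in powers of the modes $|n|>M$, with symmetric coefficients $c_q$ depending on $\Pi_Mv$, $v\in\cU$. Cauchy's estimate for $Y_t$ in $H^1$ gives $n_1^2|c_q|\le C^q|n_2|\cdots|n_q|$, with $C$ independent of $M$. A small complex translation of $\Pi_Mv$ gains a factor $e^{-c|\fm|}$, where $\fm=-\sum n_i$ and $c=c(M)>0$. Hence, for $|n_1|\ge|n_2|\ge\cdots$,
$$|c_q|\le C^qe^{-c|\fm|}|n_1|^{-1}|n_3|\cdots|n_q| .$$
The part of $Q$ with $n\le M$ and the terms with $q\le1$ give bounded contributions to $\{Q,\chi_t\circ\Pi_d\}$ on $\cU$. For the rest we use Lemma~\ref{pair}, together with $|v_n|\lesssim|n|^{1-s}$ and $\Lambda\le(M+|\fm|)\prod_{i\ge3}|n_i|$. The $L^h$ norm on $\cU$ is at most $h$ times
$$\sum_{q\ge2}\sum_{\fm\in\Z}C^qe^{-c|\fm|}(q+|\fm|)^s(M+|\fm|)^2\Big(\sum_{n>M}n^{4-s}\Big)^{q-2},$$
which is finite for $M$ large. By Lemma~\ref{yud}, $\mu(\cA)>0$ implies $\mu(\fB(\cA))>0$. The same argument applies to the reversed flow, and (i) follows by inner regularity.
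\end{proof}

\section{Proof of Theorems~\ref{main} and \ref{meas}}
Let $\delta>0$. Choose $\Xi$ with $\mu(\Xi)>1-\delta$, and let $\e\le\e_0(\delta)$ be small.

\step{First step: the transformations}
An exponential variable lies within $h\ell$ of $\{\ell,2\ell,\dots\}$ with probability $O(h)$, since its density decreases. Moreover $\sum M_\nu r_\nu^{0.05}\to0$ as $\e\to0$. By Proposition~\ref{kam} there is thus a compact set $G\subset\Xi$, with $\mu(G)\ge1-2\delta$, whose points lie in a good cell of every generation and satisfy
\begin{equation}\label{margin}
{\rm dist}\big(\xi_n,\{\ell_{\nu,n},2\ell_{\nu,n},\dots\}\big)\ge r_\nu^{0.05}\ell_{\nu,n}\qquad(\nu\ge0,\ n\le M_\nu).
\end{equation}
Since $\chi_\nu$ is translation invariant, $\phi_\nu^t$ preserves $P$ and commutes with translations. The time one map of the Hamiltonian $\chi_\nu(v,P(v))$ is therefore
$$\Phi_\nu=\tau_{\alpha_\nu}\circ\phi^1_\nu,\qquad\alpha_\nu=\int_0^1\partial_\varpi\chi_\nu\circ\phi_\nu^t\,dt,\qquad\varpi=P(v).$$
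By \eqref{field} and \eqref{esmall}, along this flow each $J_n$ changes by at most $r_\nu^{0.1}\rho_{\nu+1}^2$, and the $H^\sigma$ norms, $0\le\sigma\le s$, grow at most by the factor $\exp(r_\nu^{0.1})$. The same is true for the flows of $\chi_\nu^d$. These converge to the flow above in $\ell^1$, uniformly on compact sets, by Gronwall's lemma for $\phi_\nu^t$.

Put $\Phi^\nu=\Phi_0\circ\dots\circ\Phi_{\nu-1}$. By \eqref{margin}, a point of $\T_G$ stays away from the boundary of its cell of generation $i+1$ while $\Phi_{\nu-1},\dots,\Phi_i$ are applied. So $\Phi^\nu$ is well defined and continuous on $\T_G$. Its image is bounded in $H^\sigma$ for each $\sigma<s-1/2$, uniformly in $\nu$.

\step{Second step: convergence}
We have $\Phi^\nu=\tau_{\alpha^\nu}\circ\phi^\nu$, where $\phi^\nu=\phi_0^1\circ\dots\circ\phi_{\nu-1}^1$ and $\alpha^{\nu+1}=\alpha^\nu\circ\phi_\nu^1+\alpha_\nu$. The pair $(\phi^\nu,\alpha^\nu)$ is holomorphic on $\cV(\cD_\nu)$ with values in $\ell^1\times\C$, and it is bounded uniformly in $\nu$. We compose it with $\phi_\nu^t$ and apply the Schwarz lemma on $|t|\le r_\nu^{-0.1}$. This shows that consecutive pairs differ by $O(r_\nu^{0.1})$. Hence $\Phi^\nu$ converges uniformly on $\T_G$ to a continuous map $\Phi$, in $\ell^1$ and, by interpolation, in every $H^\sigma$ with $\sigma<s-1/2$. For small $\e$,
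\begin{equation}\label{close}
\|\Phi(v)-v\|_{\ell^1}\le\delta,\qquad\sup_n|J_n(\Phi(v))-J_n(v)|\le2r_0^{2.3}\le\tfrac12\e^{1/10}.
\end{equation}

\step{Third step: $\Phi$ maps rotations to solutions}
Let $Z_\nu=H^{(\nu)}-\cR_\nu$, and set $\varpi=P$. The flow of $Z_\nu$ is a rotation $v\mapsto e^{it\omega^\nu}v$, with $\omega^\nu=\omega^\nu(J)$. Each $\omega_n^\nu$ converges uniformly on $G$ to a limit $\omega_n$, because the first derivatives of $W_i$ are $O(r_i^{2.14})$.

By \eqref{field} the maps $\phi^t_i$ are analytic in each Sobolev space, and only the translations lose a derivative. So $\Phi^\nu$ is $C^1$ from $H^4$ to $H^3$ near $\T_G$, and its differential is a symplectic automorphism of $H^3$. The latter property holds for the truncated flows and passes to the limit. Since $H\circ\Phi^\nu=Z_\nu+\cR_\nu$, for $v\in\T_G$ the curve $v^\nu(t)=\Phi^\nu(e^{it\omega^\nu}v)$ satisfies
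\begin{equation}\label{approx}
\dot v^\nu=X_H(v^\nu)-d\Phi^\nu[Y+(\partial_\varpi\cR_\nu)X_P],
\end{equation}
where $Y$ is the field of $\cR_\nu$ at fixed $\varpi$. At points of $\T_G$ we have, dropping the index $\nu$, $|\partial_\varpi\cR|\lesssim\eta\rho^{-2}$ and
$$|Y_{\pm n}|\lesssim MR_n\eta\rho^{-2},\quad|dJ_n[Y]|\lesssim M\eta\quad(n\le M),\qquad\sum_{|n|>M}|Y_n|\lesssim M\eta\rho^{-1}.$$
For the last bound we use \eqref{tail} and the inequality $|n_1|\le M|k|+\sum_{i\ge2}|n_i|$, valid for the monomials of \eqref{ham}. It follows that $(v+tY,P(v))\in\cV(\cD_\nu)$ for complex $|t|\le r_\nu^{-1/2}$. By Cauchy's estimate, $d\phi^\nu[Y]$ and $d\alpha^\nu[Y]$ are $O(r_\nu^{1/2})$. Also $dP[Y]=0$ and $d\Phi^\nu[X_P]=X_P\circ\Phi^\nu$. So the last term of \eqref{approx} tends to zero in $\ell^1$, uniformly in $t$. Passing to the limit in the integrated equation, we find that
\begin{equation}\label{sol}
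u(t)=\Psi\circ\Phi(e^{it\omega}v)
\end{equation}
is a global solution of \eqref{gbo}.

\step{Fourth step: measure of the image}
Apply Proposition~\ref{gauss}(ii) and Lemma~\ref{yud} to each $\Phi_i$, letting $d\to\infty$, and then let $\nu\to\infty$. For small $\e$ we get $\mathcal L(\Phi(\cA))\le(1+\delta)\mathcal L(\cA)$ for all compact $\cA\subset\T_G$. Let $\tilde\mu=\Phi_*({\bf1}_{\T_G}\mu)$. By inner regularity, every Borel set $\mathcal B$ satisfies
$$\mu(\mathcal B)\ge e^{-2\delta}\tilde\mu(\mathcal B)^{1+\delta}\ge\tilde\mu(\mathcal B)-3\delta .$$
Since $\tilde\mu$ has mass at least $1-2\delta$, we conclude that
\begin{equation}\label{tv}
\tilde\mu\ll\mu,\qquad\|\tilde\mu-\mu\|_{TV}\le8\delta,\qquad\mu(\Phi(\T_G))\ge1-5\delta .
\end{equation}

\begin{proof}[End of the proof of Theorem~\ref{main}]
Let $\delta=\delta(\e)$ tend to zero so slowly that $\e\le\e_0(\delta)$, and set $\Sigma_\e=\Psi(\Phi(\T_G))$. This set is compact in every $H^\sigma$, $\sigma<s-1/2$, and it is invariant by \eqref{sol}. The solution \eqref{sol} is a continuous function on a compact torus, evaluated along a one parameter group of rotations. Hence it is almost periodic. The bound on $\gamma_n=J_n/n$ follows from \eqref{close}. Finally $\mu(\Sigma_\e)=\fB_*\mu(\Phi(\T_G))$ tends to one, by \eqref{tv} and Proposition~\ref{gauss}(i).
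\end{proof}

\begin{proof}[Proof of Theorem~\ref{meas}]
By Proposition~\ref{gauss}(i), $\fB_*\varrho=f\mu$ with $f\in L^1(\mu)$. Rotations whose angles depend on the actions preserve $\mu$, so $f$ is invariant under the flow of $H_2+H_4$. By \eqref{Aform}, a nontrivial integer combination of the frequencies of this flow is a nonconstant affine function of $J$, and so it is almost surely nonzero. The flow is thus ergodic on almost every torus, and $f$ depends only on $J$. By \eqref{sol},
$$\varrho_\e=(\Psi\circ\Phi)_*(f{\bf1}_{\T_G}\mu)$$
is invariant under \eqref{gbo}. It is carried by $\Sigma_\e$, and $\varrho_\e\ll\mu$ by \eqref{tv} and Proposition~\ref{gauss}(i). If $\tilde f$ is bounded and Lipschitz on $\ell^1$, then \eqref{close} and \eqref{tv} give
$$\|\varrho_\e-\varrho\|_{TV}\le2\|f-\tilde f\|_{L^1(\mu)}+\delta\,{\rm Lip}(\tilde f)+8\delta\sup|\tilde f| .$$
We let $\e\to0$ and then $\tilde f\to f$ in $L^1(\mu)$.
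\end{proof}

\end{document}
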